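\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{con}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{nt}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PS}{\mathbb{P}}
\newcommand{\mcal}{\mathcal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\B}{Big}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[On the Cone conjecture]{On the Cone conjecture for Calabi-Yau varieties with many birational automorphisms and for smoothings}
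\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lazi\'c and Peternell proved the Cone conjecture for Calabi-Yau manifolds with Picard number two and infinitely many birational automorphisms. We extend their theorem to every Picard number. We then show that Morrison's form of the conjecture, together with the finiteness of minimal models, passes from a Calabi-Yau variety with canonical singularities to the very general fibre of any projective smoothing. Both results hold in every dimension, and neither uses abundance.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The nef and the movable cone of a Calabi-Yau manifold need not be polyhedral. Morrison \cite{Mor93} and Kawamata \cite{Kaw97} predicted that they become so modulo the symmetries of the manifold. In this paper a \emph{Calabi-Yau variety} is a normal complex projective variety $X$ with canonical singularities, $K_X\sim0$ and $H^1(X,\mcal O_X)=0$. It is \emph{minimal} if it is $\Q$-factorial and terminal, and it is a \emph{Calabi-Yau manifold} if it is smooth. Kawamata's form of the prediction reads as follows.

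\begin{con}\label{con:K}
Let $X$ be a minimal Calabi-Yau variety. Then the actions of $\Aut(X)$ on $\Nef(X)\cap\Eff(X)$ and of $\Bir(X)$ on $\overline{\Mov}(X)\cap\Eff(X)$ have rational polyhedral fundamental domains.
\end{con}

Morrison's form uses instead the cones $\Nef^+(X)$ and $\Mov^+(X)$ spanned by the rational classes in $\Nef(X)$ and $\overline{\Mov}(X)$. The two versions of each cone contain the same big classes. We state this form for a whole birational class. A \emph{model} of $X$ is a Calabi-Yau variety birational to $X$.

\begin{con}\label{con:M}
Let $X$ be a Calabi-Yau variety.
\begin{enumerate}
\item For every minimal model $X'$ of $X$, the action of $\Aut(X')$ on $\Nef^+(X')$ has a rational polyhedral fundamental domain.
\item The same holds for the action of $\Bir(X')$ on $\Mov^+(X')$.
\item $X$ has finitely many minimal models up to isomorphism.
\end{enumerate}
\end{con}

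For $X$ minimal, let $\mcal A(X)$ and $\mcal B(X)$ be the images of $\Aut(X)$ and $\Bir(X)$ in $\GL(N^1(X)_\R)$. Building on Oguiso's work \cite{Og14}, Lazi\'c and Peternell \cite{LP13} proved Conjecture \ref{con:K} for manifolds with $\rho(X)=2$ and $\mcal B(X)$ infinite; see \cite{Zh14} for singular varieties. Their theorem is the case $\rho=2$ of part (1) of our first result.

\begin{thm}\label{thm:A}
Let $X$ be a minimal Calabi-Yau variety with Picard number $\rho$.
\begin{enumerate}
\item If $\mcal B(X)$ contains a torsion-free subgroup of cohomological dimension at least $\rho-1$, then Conjectures \ref{con:K} and \ref{con:M} hold for $X$.
\item If $\mcal B(X)$ has finite covolume on $\Mov(X)$, then it has a rational polyhedral fundamental domain on $\Mov^+(X)$. If $\mcal A(X)$ has finite covolume on $\Amp(X)$, then it has one on $\Nef^+(X)$.
\end{enumerate}
\end{thm}

Finite covolume is defined in Notation \ref{nt:cone}. Our main result makes no assumption on the group or the Picard number of the manifold.

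\begin{thm}\label{thm:B}
Let $\mcal X\to T$ be a flat projective morphism onto a smooth curve, whose general fibre is a Calabi-Yau manifold. Assume that one fibre $X_0$ is a Calabi-Yau variety, possibly singular, which satisfies Conjecture \ref{con:M}. Then the very general fibre satisfies Conjecture \ref{con:M}.
\end{thm}

Hence, for Conjecture \ref{con:M}, it is enough to find the large group of Theorem \ref{thm:A}(1) on a minimal model of a degeneration. More generally, the conjecture propagates along extremal transitions, such as conifold transitions, from the resolution to the very general smoothing.

The closest earlier result that I know is due to Lutz \cite{Lu24}: the conjecture for the nef cone is invariant under smooth deformations of Calabi-Yau threefolds. Cones in families are also studied in \cite{CLLZ25}. Theorem \ref{thm:B} allows any dimension, a singular special fibre and a change of Picard number, and it covers the movable cone and all minimal models.

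Finally, we return to Picard number two, where the hypothesis on the group can be replaced by a necessary and sufficient numerical condition.

\begin{thm}\label{thm:C}
Let $X$ be a Calabi-Yau manifold of dimension $n$ with $\rho(X)=2$, and let $A$ be an ample class. Then parts (1) and (2) of Conjecture \ref{con:M} hold for $X$ if and only if
\begin{equation}\label{eq:vol}
\vol(y+tA)=O(t^{n/2})\quad\text{as }t\to0^+
\end{equation}
for every class $y$ spanning an irrational boundary ray of $\overline{\Mov}(X)$. If \eqref{eq:vol} holds for one such class, then $\Bir(X)$ is infinite and Conjecture \ref{con:K} holds.
\end{thm}

I do not prove \eqref{eq:vol} in general. Thus the full conjecture in Picard number two is not settled here.

The proofs use Looijenga's reduction theory \cite{Lo14}. Theorems \ref{thm:B} and \ref{thm:C} also use Birkar's boundedness theorem \cite{Bi23} and recent finiteness theorems of Serebrennikov \cite{Se26}, which extend results of Szendr\H{o}i \cite{Sz99} on threefolds. With these we turn Conjecture \ref{con:M} into a statement about divisors in which no group appears (Theorem \ref{thm:criterion}). It is this statement that deforms.

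Relations between the forms of the conjecture are studied in \cite{GLSW24}. In the direction opposite to Theorem \ref{thm:A}(1), Xu \cite{Xu26} derives cocompactness of $\mcal B(X)$ from the conjecture for certain threefolds.

\section{Preliminaries}

This section fixes the notation and states the results on which we rely.

Let $X$ be a minimal Calabi-Yau variety. We write $\Amp(X)$, $\Mov(X)$ and $\B(X)$ for the interiors of the nef, the movable and the pseudo-effective cone. The classes of integral Weil divisors form a lattice $\Lambda(X)\subseteq N^1(X)_\R$. It contains the lattice $N^1(X)$ of Cartier classes with finite index.

A birational map between minimal Calabi-Yau varieties is an isomorphism in codimension one. It therefore identifies the lattices $\Lambda$, the cones $\Mov$ and $\B$, and the volume functions. It is an isomorphism if it takes some ample class to an ample class \cite[Lemma 1.5]{Kaw97}. Every Calabi-Yau variety receives a crepant birational morphism from a minimal one \cite[Corollary 1.4.3]{BCHM}.

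\begin{nt}\label{nt:cone}
Let $\Lambda$ be a lattice of rank $\rho$, and let $C\subseteq\Lambda_\R$ be a non-empty open convex cone whose closure contains no line. Let $\Gamma\subseteq\GL(\Lambda)$ be a group preserving $C$. We denote by $C^+$ the cone spanned by $\overline C\cap\Lambda$, and write $x<y$ if $y-x\in C$. For $x\in C$, let $\beta(x)$ be the Lebesgue measure of the bounded open set
$$I(x)=\{y\in\Lambda_\R\mid -x<y<x\}.$$
A point $e\in C\cap\Lambda$ is \emph{indecomposable} if $I(e)\cap\Lambda=\{0\}$.

The group $\Gamma$ is discrete and preserves the Hilbert metric on $\PS C$, so it acts properly discontinuously there. We say that it has \emph{finite covolume} on $C$ if $\{x\in C\mid\beta(x)\leq1\}/\Gamma$ has finite Lebesgue measure. This holds in particular when $\PS C/\Gamma$ is compact.
\end{nt}

Every extreme point of the convex hull of $C\cap\Lambda$ is indecomposable. Hence the next result is contained in \cite[Proposition-Definition 4.1 and Application 4.14]{Lo14}.

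\begin{thm}\label{thm:Looijenga}
The action of $\Gamma$ on $C^+$ has a rational polyhedral fundamental domain in each of the following cases:
\begin{enumerate}
\item the $\Gamma$-translates of some rational polyhedral cone in $C^+$ cover $C$;
\item $\Gamma$ has finitely many orbits on the set of indecomposable points.
\end{enumerate}
\end{thm}

We need the chamber decomposition of the movable cone, see \cite[Corollary 1.1.5]{BCHM} and \cite[Theorem 5.7]{Kaw88}.

\begin{thm}\label{thm:chambers}
Let $X$ be a minimal Calabi-Yau variety. Every rational polyhedral cone in $\Mov(X)\cup\{0\}$ is a finite union of cones $\phi_j^*\Sigma_j$, where $\phi_j\colon X\dashrightarrow X_j$ is a birational map to a minimal model and $\Sigma_j\subseteq\Nef(X_j)$ is rational polyhedral. Moreover, $\Nef(X)$ is locally rational polyhedral inside $\B(X)$.
\end{thm}

The last ingredient is due to Birkar and Serebrennikov.

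\begin{thm}\label{thm:finite}
Let $X$ be a minimal Calabi-Yau variety and let $v>0$.
\begin{enumerate}
\item Up to isomorphism, only finitely many minimal models of $X$ carry a nef and big integral Weil divisor of volume at most $v$.
\item $\Aut(X)$ has finitely many orbits on the set of classes in $\Amp(X)\cap\Lambda(X)$ of volume at most $v$.
\end{enumerate}
\end{thm}

Indeed, the varieties in (1) form a bounded family by \cite[Corollary 1.6]{Bi23}, so they carry very ample divisors of bounded degree. By \cite{Se26}, a crepant birational class of klt Calabi-Yau varieties contains only finitely many such varieties. The same paper shows that the automorphism group of a klt Calabi-Yau variety has finitely many orbits on the ample Cartier classes of a given volume. This gives (2) after multiplying by the index of $N^1(X)$ in $\Lambda(X)$.

\section{Indecomposable classes}

We bound the number of orbits of indecomposable points in two ways. The first is a packing argument. The sets $x+I(x)$ that it uses are the Macbeath regions of convex geometry.

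\begin{pro}\label{pro:covolume}
In Notation \ref{nt:cone}, assume that $\Gamma$ has finite covolume on $C$. Then it has a rational polyhedral fundamental domain on $C^+$.
\end{pro}
\begin{proof}
For an indecomposable point $e$, set
$$U_e=e+\tfrac16I(e)=\{x\mid\tfrac56e<x<\tfrac76e\}.$$
We claim that the cones $\R_{>0}U_e$ are pairwise disjoint. Assume that $x\in U_e$ and $tx\in U_{e'}$, where by symmetry $t\geq1$. Then
$$\tfrac57te<e'<\tfrac75te.$$
If $t\geq\frac75$, then $e<e'$, so $e\in I(e')$, which is impossible. Hence $t<\frac75$ and $0<e'<2e$. This means that $e'-e\in I(e)$, so $e'=e$.

On $U_e$ we have $\beta\leq(7/6)^\rho\beta(e)$. Therefore the set
$$V_e=\tfrac67\beta(e)^{-1/\rho}\,U_e$$
is contained in $\{\beta\leq1\}$, and its measure is $7^{-\rho}$. The stabiliser of $e$ in $\Gamma$ preserves $I(e)$. It is thus finite, and so it embeds into $\GL_\rho(\Z/3\Z)$. Consequently, different orbits of indecomposable points give disjoint subsets of $\{\beta\leq1\}/\Gamma$, each of measure at least $7^{-\rho}3^{-\rho^2}$. There are only finitely many orbits, and Theorem \ref{thm:Looijenga}(2) applies.
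\end{proof}

The second way is to bound the volumes of the indecomposable ample classes.

\begin{thm}\label{thm:criterion}
For a Calabi-Yau variety $X$ of dimension $n$, the following are equivalent.
\begin{enumerate}
\item[(a)] Conjecture \ref{con:M} holds for $X$.
\item[(b)] There is $v>0$ with the following property. If $Z$ is a model of $X$ and $H$ is an ample $\Q$-divisor on $Z$ with $H^n>v$, then there is a nef Cartier divisor $M\not\equiv0$ on $Z$ such that $H-M$ is nef.
\item[(c)] There is $v>0$ with the following property. If $Z$ is a minimal model of $X$ and $H$ is an ample $\Q$-divisor on $Z$ with $H^n>v$, then there is a nef integral Weil divisor $M\not\equiv0$ on $Z$ such that $H-M$ is nef.
\end{enumerate}
\end{thm}
\begin{proof}
Assume (a), and let $X_1,\dots,X_k$ be the minimal models of $X$. For each $i$, choose nef Cartier divisors $M_{ij}\not\equiv0$ which span a fundamental domain $\Pi_i$ in $\Nef^+(X_i)$. Set
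$$v=\max_i\Big(\sum_jM_{ij}\Big)^n.$$
Let $Z$ and $H$ be as in (b), and let $\pi\colon X_i\to Z$ be a crepant birational morphism. After composing $\pi$ with an automorphism of $X_i$, we have $\pi^*H\equiv\sum_ja_jM_{ij}$ with $a_j\geq0$. Since $H^n>v$, some $a_j$ is at least $1$. For this $j$, both $N=M_{ij}$ and $\pi^*H-N$ are nef. In particular, $N$ has degree zero on all curves contracted by $\pi$.

By the relative basepoint free theorem \cite[Theorem 3.24]{KM98}, for every $m\gg0$ the divisor $mN$ is linearly equivalent to the pullback of a Cartier divisor on $Z$. Taking two consecutive values of $m$, we get $N\sim\pi^*M$ with $M$ Cartier. This proves (b), which clearly implies (c).

Now assume (c), and let $X'$ be a minimal model. Let $H\in\Amp(X')\cap\Lambda(X')$ satisfy $H^n>2^nv$. Applying (c) to $\frac12H$, we find a non-zero nef class $M\in\Lambda(X')$ such that $H-M$ and $H+M$ are ample. This has two consequences. First, $H$ is not indecomposable. Second, $H$ does not minimise the degree with respect to a fixed polarisation on $\Amp(X')\cap\Lambda(X')$.

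By the first consequence, all indecomposable points of $\Amp(X')$ have volume at most $2^nv$. So part (1) of Conjecture \ref{con:M} follows from Theorems \ref{thm:finite}(2) and \ref{thm:Looijenga}(2). By the second, every minimal model carries an ample integral Weil divisor of volume at most $2^nv$. So part (3) follows from Theorem \ref{thm:finite}(1).

For part (2), take $X_i$ and $\Pi_i$ as above, and fix birational maps $\phi_i\colon X'\dashrightarrow X_i$. By Theorem \ref{thm:chambers} and part (1), every class in $\Mov(X')$ lies in $\psi^*\Pi_i$ for some $i$ and some birational map $\psi\colon X'\dashrightarrow X_i$. Since
$$\psi^*\Pi_i=(\phi_i^{-1}\circ\psi)^*\phi_i^*\Pi_i,$$
the $\Bir(X')$-translates of $\sum_i\phi_i^*\Pi_i\subseteq\Mov^+(X')$ cover $\Mov(X')$. We conclude by Theorem \ref{thm:Looijenga}(1).
\end{proof}

\section{$\Nef(X)$ and $\overline{\Mov}(X)$ when $\Bir(X)$ is large}

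\begin{proof}[Proof of Theorem \ref{thm:A}]
Part (2) is a special case of Proposition \ref{pro:covolume}. For part (1) we may assume that $\rho\geq2$. Let $\Gamma\subseteq\mcal B(X)$ be the given subgroup.

\vskip .2cm
(i) We first show that $\Gamma$ acts cocompactly. Being torsion-free, it acts freely on the contractible manifolds $\PS\Mov(X)\subseteq\PS\B(X)$. Thus $\PS\Mov(X)/\Gamma$ is an aspherical manifold of dimension $\rho-1$ with fundamental group $\Gamma$. It is compact, since otherwise $\Gamma$ would have cohomological dimension at most $\rho-2$, see \cite[VIII.8.1]{Br82}.

This compact manifold is open in the connected manifold $\PS\B(X)/\Gamma$. Hence $\Mov(X)=\B(X)$, and there is a rational polyhedral cone $\Sigma$ such that
$$\bigcup_{g\in\Gamma}g\Sigma=\B(X)\cup\{0\}.$$

\vskip .2cm
(ii) Next we prove Conjecture \ref{con:M}. Its part (2) follows from Theorem \ref{thm:Looijenga}(1). Write $\Sigma=\bigcup_j\phi_j^*\Sigma_j$ as in Theorem \ref{thm:chambers}, and let $H$ be a real ample class on a minimal model $X'$. By (i), there is a birational map $\psi\colon X\dashrightarrow X'$ with $\psi^*H\in\phi_j^*\Sigma_j$ for some $j$. The open cone $\psi^*\Amp(X')$ meets $\phi_j^*\Nef(X_j)$, hence also its interior. So $\iota=\phi_j\circ\psi^{-1}\colon X'\to X_j$ is an isomorphism, and $H\in\iota^*\Sigma_j$. This gives part (3).

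For each $j$ with $X_j\simeq X'$, fix one isomorphism $\iota_j\colon X'\to X_j$. We have just shown that the $\Aut(X')$-translates of $\sum_j\iota_j^*\Sigma_j$ cover $\Amp(X')$. Part (1) follows from Theorem \ref{thm:Looijenga}(1).

\vskip .2cm
(iii) Finally, we show that every non-zero pseudo-effective class $D\in\Lambda(X)$ is big. Let $n=\dim X$, fix an ample divisor $A$, and set $\deg x=x\cdot A^{n-1}$. Choose $c>0$ such that $\deg\geq c$ on the non-zero pseudo-effective classes in $\Lambda(X)$, and such that $\vol(x)\geq c(\deg x)^n$ for $x\in\Sigma$.

For every integer $m>0$, pick $g_m\in\Gamma$ with $g_m(A+mD)\in\Sigma$. This class has degree at least $m\deg(g_mD)\geq cm$. Therefore
$$\vol\big(D+\tfrac1mA\big)=m^{-n}\vol\big(g_m(A+mD)\big)\geq c^{n+1},$$
and $D$ is big by the continuity of the volume.

It follows that $\Eff(X)=\B(X)\cup\{0\}=\Mov^+(X)$. Together with Theorem \ref{thm:chambers}, this also gives $\Nef(X)\cap\Eff(X)=\Nef^+(X)$. Now Conjecture \ref{con:K} follows from (ii).
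\end{proof}

In the next proof, the passage from an infinite group to \eqref{eq:vol} is the computation of Lesieutre \cite{Le22} and Hoff--Stenger \cite{HS21}. Our concern is the converse.

\begin{proof}[Proof of Theorem \ref{thm:C}]
Assume that $y$ spans an irrational boundary ray of $\overline{\Mov}(X)$ and satisfies \eqref{eq:vol}. Consider the continued fraction convergents to this ray which lie on the same side as $A$. They give classes
$$D_i=a_iy+b_iA\in N^1(X)\cap\Mov(X)$$
on pairwise distinct rays, with $a_i,b_i>0$, $a_i\to\infty$ and $a_ib_i$ bounded. By \eqref{eq:vol}, the numbers
$$\vol(D_i)=a_i^n\vol\big(y+\tfrac{b_i}{a_i}A\big)=O\big((a_ib_i)^{n/2}\big)$$
are bounded. By Theorems \ref{thm:chambers} and \ref{thm:finite}(1), after passing to a subsequence there are a minimal model $X'$ and birational maps $\psi_i\colon X\dashrightarrow X'$ with $D_i\in\psi_i^*\Nef(X')$.

Suppose that $\mcal B(X)$ is finite. The cones $\psi_i^*\Nef(X')$ lie in one $\mcal B(X)$-orbit, so one of them contains infinitely many $D_i$. All but at most two of these are ample on $X'$. Then $\mcal A(X')$ is infinite by Theorem \ref{thm:finite}(2). This is a contradiction, since $\mcal A(X')$ embeds into $\mcal B(X)$. Hence $\mcal B(X)$ is an infinite subgroup of $\GL_2(\Z)$, and so it contains a copy of $\Z$. By Theorem \ref{thm:A}(1), both conjectures hold.

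If $\overline{\Mov}(X)$ has no irrational boundary ray, then it is rational polyhedral. So is the nef cone of every minimal model, by Theorem \ref{thm:chambers}. Parts (1) and (2) of Conjecture \ref{con:M} then follow from Theorem \ref{thm:Looijenga}(1).

Conversely, assume part (2) of Conjecture \ref{con:M}. Let $y$ and $y'$ span the boundary rays of $\overline{\Mov}(X)$, the first ray being irrational. Then $\Mov^+(X)$ is not a finite union of rational polyhedral cones, so $\mcal B(X)$ is infinite. By \cite[Section 3]{LP13}, some $g\in\mcal B(X)$ satisfies $gy=\lambda y$ and $gy'=\lambda^{-1}y'$ with $\lambda>1$. The continuous function
$$\vol(ay+by')/(ab)^{n/2},\qquad a,b>0,$$
is invariant under $g$ and under scaling. It is therefore bounded, which gives \eqref{eq:vol}.
\end{proof}

\section{$\Nef(X)$ and $\overline{\Mov}(X)$ under smoothing}

\begin{nt}\label{nt:family}
Let $\mcal X\to T$ be as in Theorem \ref{thm:B}, of relative dimension $n$, with special fibre $X_0$ over $0\in T$. Let $X$ be the geometric generic fibre, defined over $\overline{\C(T)}$.

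For very general $t\in T$, there is an isomorphism of fields $\overline{\C(T)}\simeq\C$ which identifies $X$ with $X_t$, see \cite[Lemma 2.1]{Vi13}. One obtains it by defining the family over a countable algebraically closed field and taking $t$ generic over that field. Thus the same holds for finitely many families and divisors simultaneously. Conjecture \ref{con:M} is invariant under isomorphisms of the ground field, so it suffices to prove it for $X$.

The hypotheses are preserved by finite base change, and $\Pic(X)$ is finitely generated. We may therefore assume that every line bundle on $X$ is defined over $\C(T)$. After shrinking $T$ around $0$, all other fibres are Calabi-Yau manifolds. Then $\mcal X$ is normal and Gorenstein, because all fibres are. After shrinking again, $K_{\mcal X}\sim0$ and $X_0\sim0$. By inversion of adjunction \cite[Theorem 5.50]{KM98}, the pair $(\mcal X,X_0)$ is plt.

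Let $N_1(X)$ be the group of integral $1$-cycles on $X$ modulo numerical equivalence. We denote by $d$ the index of $N^1(X)$ in $\Hom(N_1(X),\Z)$.
\end{nt}

We first degenerate each polarised minimal model of $X$ to a model of $X_0$. The limit depends on the polarisation and need not be minimal. This is why Theorem \ref{thm:criterion}(b) was stated for all models.

\begin{lem}\label{lem:limit}
Let $X'$ be a minimal model of $X$, and let $H$ be an ample $\Q$-divisor on $X'$. Then there are a flat projective morphism $\mcal Z\to T$ and a relatively ample $\Q$-Cartier $\Q$-divisor $\mcal H$ on $\mcal Z$ such that:
\begin{enumerate}
\item the geometric generic fibre of $\mcal Z$ is $X'$, and $\mcal H|_{X'}\sim_\Q H$;
\item the fibre $Z_0$ is a model of $X_0$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $D$ be the strict transform of $H$ on $X$. The varieties $X$ and $X'$ are isomorphic in codimension one, so $X'$ is the ample model of $D$. Let $\widetilde{\mcal X}\to\mcal X$ be a small $\Q$-factorialisation. By the choice of the base, there is an effective $\Q$-divisor $\mcal D$ on $\widetilde{\mcal X}$ with $\mcal D|_X\sim_\Q D$.

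For a small rational $\varepsilon>0$, the pair $(\widetilde{\mcal X},\varepsilon\mcal D)$ is klt, and $K_{\widetilde{\mcal X}}+\varepsilon\mcal D\sim_\Q\varepsilon\mcal D$ is big over $T$. Let $\mcal Z$ be its log canonical model over $T$, which exists by \cite[Theorem 1.2]{BCHM}. Let $\mcal H$ be the pushforward of $\mcal D$. Then (1) holds.

The map $\mcal X\dashrightarrow\mcal Z$ extracts no divisors. Hence $Z_0$ has a single component, namely the strict transform of $X_0$, and this component has multiplicity one. Being a Cartier divisor on a normal variety, $Z_0$ is therefore reduced.

A rational top form which trivialises $K_{\mcal X}+X_0$ also trivialises $K_{\mcal Z}+Z_0$. So the two pairs have the same log discrepancies. These are all positive, except for that of $X_0$, and $X_0$ is not exceptional over $\mcal Z$. Thus $(\mcal Z,Z_0)$ is plt. By \cite[Theorem 5.50 and Proposition 5.51]{KM98}, the fibre $Z_0$ is normal and klt.

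By adjunction $K_{Z_0}\sim0$, so the singularities of $Z_0$ are canonical. Finally, $X_0$ and $Z_0$ are birational and have rational singularities, so $H^1(Z_0,\mcal O_{Z_0})=0$.
\end{proof}

A line bundle on $Z_0$ need not deform, since $H^2(X,\mcal O_X)$ may be non-zero. We deform its topological class instead. The essential point of the next lemma is that the factor $d$ does not depend on $X'$ or on $H$.

\begin{lem}\label{lem:lift}
In the situation of Lemma \ref{lem:limit}, let $M_0\not\equiv0$ be a nef Cartier divisor on $Z_0$ such that $\mcal H|_{Z_0}-dM_0$ is nef. Then there is a nef integral Weil divisor $M\not\equiv0$ on $X'$ such that $H-M$ is nef.
\end{lem}
\begin{proof}
Write $H_s=\mcal H|_{Z_s}$ for $s\in T$. By proper base change, there is a disc $\Delta\subseteq T$ around $0$ such that $c_1(M_0)$ extends to a class $\mu\in H^2(\mcal Z_\Delta,\Z)$. Choose $t\in\Delta$ very general, so that the following two conditions hold:
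\begin{enumerate}
\item an isomorphism of fields identifies $(X_t,Z_t,H_t)$ with $(X,X',\mcal H|_{X'})$;
\item every irreducible component of the relative Hilbert scheme of $\mcal Z/T$ which has a point over $t$ dominates $T$.
\end{enumerate}
By the first condition, it is enough to construct $M$ on $Z_t$.

\vskip .2cm
(i) Let $C\subseteq Z_t$ be an irreducible curve. The components of the Hilbert scheme are projective over $T$. By the second condition, $C$ is a member of a flat family parametrised by a smooth curve $T'$ which is finite and surjective over $T$. Every connected component of the preimage of $\Delta$ in $T'$ maps onto $\Delta$. Hence $C$ is homologous in $\mcal Z_\Delta$ to an effective $1$-cycle on $Z_0$. The assumptions on $M_0$ now give
\begin{equation}\label{eq:curves}
0\leq d\,\mu\cdot C\leq H_t\cdot C.
\end{equation}
Moreover, $Z_t$ and $Z_0$ are homologous in $\mcal Z_\Delta$. Since $M_0$ is nef and not numerically trivial, we get
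\begin{equation}\label{eq:nonzero}
\mu|_{Z_t}\cdot H_t^{n-1}=M_0\cdot H_0^{n-1}>0.
\end{equation}

\vskip .2cm
(ii) Let $p\colon W\to X_t$ be a composition of blow-ups with smooth centres such that the induced birational map $q\colon W\to Z_t$ is a morphism. By the formula for the cohomology of a blow-up,
$$q^*(\mu|_{Z_t})=p^*\nu+[E],$$
where $\nu\in H^2(X_t,\Z)$ and $E$ is an integral $p$-exceptional divisor.

On a projective manifold, a numerically trivial $1$-cycle is torsion in homology \cite{Li68}. So $\nu$ defines an element of $\Hom(N_1(X_t),\Z)$. By the definition of $d$, there is a divisor $G$ on $X_t$ which has the same degree as $d\nu$ on every curve. The integral divisor $N=p^*G+dE$ then satisfies
$$N\cdot C'=d\,\mu\cdot q_*C'\quad\text{for every curve }C'\subseteq W.$$

Set $M=q_*N$. As $Z_t$ is $\Q$-factorial, the divisor $N-q^*M$ is defined. It is $q$-exceptional and numerically trivial over $Z_t$, so it vanishes by the negativity lemma. Every curve $C\subseteq Z_t$ is dominated by a curve in $W$, and therefore $M\cdot C=d\,\mu\cdot C$. By \eqref{eq:curves}, both $M$ and $H_t-M$ are nef. By \eqref{eq:nonzero}, we have $M\not\equiv0$.
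\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $v$ be the constant of Theorem \ref{thm:criterion}(b) for $X_0$. We show that $X$ satisfies Theorem \ref{thm:criterion}(c) with the constant $d^nv$.

Let $H$ be an ample $\Q$-divisor with $H^n>d^nv$ on a minimal model $X'$ of $X$. Take $\mcal Z$ and $\mcal H$ as in Lemma \ref{lem:limit}. By flatness, the ample $\Q$-divisor $\frac1d\mcal H|_{Z_0}$ has volume $H^n/d^n>v$. Since $Z_0$ is a model of $X_0$, there is a nef Cartier divisor $M_0\not\equiv0$ on $Z_0$ such that $\frac1d\mcal H|_{Z_0}-M_0$ is nef. Lemma \ref{lem:lift} now provides the required divisor on $X'$.
\end{proof}

\begin{exa}
Let $Y$ be a Calabi-Yau manifold, and let $Y\to X_0$ be a birational morphism onto a normal projective variety. Then $X_0$ is a Calabi-Yau variety, and Conjecture \ref{con:M} is the same statement for $Y$ and for $X_0$. If it holds for $Y$, then by Theorem \ref{thm:B} it holds for the very general fibre of every projective smoothing of $X_0$.

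The group is not transported in this process. For instance, let $Y\subseteq\PS^3\times\PS^3$ be Oguiso's threefold \cite{Og14}, a general complete intersection of type $(1,1)$, $(1,1)$, $(2,2)$. Then $\Bir(Y)$ is infinite. The Stein factorisation of a projection is a double cover of $\PS^3$ branched along a singular octic. Smoothing the octic gives a manifold with Picard number one, whose birational automorphism group is finite. This is why the proof deforms divisors, and only afterwards obtains automorphisms from Theorem \ref{thm:finite}.
\end{exa}

\begin{rem}
Theorem \ref{thm:B} concerns Morrison's cones. It does not assert that rational classes on the non-big boundary are effective, and the same applies to Theorem \ref{thm:A}(2). In Picard number two, Theorem \ref{thm:C} leaves exactly one possible obstruction to parts (1) and (2) of Conjecture \ref{con:M}: an irrational boundary ray $\R_+y$ of $\overline{\Mov}(X)$ for which $t^{-n/2}\vol(y+tA)$ is unbounded as $t\to0^+$. I have not been able to exclude such a ray.
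\end{rem}

\begin{thebibliography}{GLSW24}

\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~D.~Hacon, J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[Bi23]{Bi23} C.~Birkar, \emph{Geometry of polarised varieties}, Publ. Math. IH\'ES \textbf{137} (2023).

\bibitem[Br82]{Br82} K.~S.~Brown, \emph{Cohomology of groups}, Springer, 1982.

\bibitem[CLLZ25]{CLLZ25} S.~R.~Choi, X.~Li, Z.~Li, C.~Zhou, \emph{On the Morrison-Kawamata dream space and its applications}, preprint, 2025.

\bibitem[GLSW24]{GLSW24} C.~Gachet, H.-Y.~Lin, I.~Stenger, L.~Wang, \emph{The effective cone conjecture for Calabi-Yau pairs}, preprint, 2024.

\bibitem[HS21]{HS21} M.~Hoff, I.~Stenger, \emph{On the numerical dimension of Calabi-Yau 3-folds of Picard number 2}, arXiv:2111.13521.

\bibitem[Kaw88]{Kaw88} Y.~Kawamata, \emph{Crepant blowing-up of 3-dimensional canonical singularities and its application to degenerations of surfaces}, Ann. of Math. \textbf{127} (1988).

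\bibitem[Kaw97]{Kaw97} Y.~Kawamata, \emph{On the cone of divisors of Calabi-Yau fiber spaces}, Internat. J. Math. \textbf{8} (1997).

\bibitem[KM98]{KM98} J.~Koll\'ar, S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[LP13]{LP13} V.~Lazi\'c, Th.~Peternell, \emph{On the Cone conjecture for Calabi-Yau manifolds with Picard number two}, Math. Res. Lett. \textbf{20} (2013).

\bibitem[Le22]{Le22} J.~Lesieutre, \emph{Notions of numerical Iitaka dimension do not coincide}, J. Algebraic Geom. \textbf{31} (2022).

\bibitem[Li68]{Li68} D.~Lieberman, \emph{Numerical and homological equivalence of algebraic cycles on Hodge manifolds}, Amer. J. Math. \textbf{90} (1968).

\bibitem[Lo14]{Lo14} E.~Looijenga, \emph{Discrete automorphism groups of convex cones of finite type}, Compos. Math. \textbf{150} (2014).

\bibitem[Lu24]{Lu24} W.~Lutz, \emph{The Morrison cone conjecture under deformation}, preprint, 2024.

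\bibitem[Mor93]{Mor93} D.~R.~Morrison, \emph{Compactifications of moduli spaces inspired by mirror symmetry}, Ast\'erisque \textbf{218} (1993).

\bibitem[Og14]{Og14} K.~Oguiso, \emph{Automorphism groups of Calabi-Yau manifolds of Picard number 2}, J. Algebraic Geom. \textbf{23} (2014).

\bibitem[Se26]{Se26} D.~Serebrennikov, \emph{Constructibility aspects of the cone conjecture}, arXiv:2604.27303.

\bibitem[Sz99]{Sz99} B.~Szendr\H{o}i, \emph{Some finiteness results for Calabi-Yau threefolds}, J. London Math. Soc. \textbf{60} (1999).

\bibitem[Vi13]{Vi13} C.~Vial, \emph{Algebraic cycles and fibrations}, Doc. Math. \textbf{18} (2013).

\bibitem[Xu26]{Xu26} K.~Xu, \emph{Picard-rank bounds for Calabi-Yau threefolds and the Integral Anosov Conjecture}, arXiv:2611.30618, version of 23 November 2026.

\bibitem[Zh14]{Zh14} D.-Q.~Zhang, \emph{Birational automorphism groups of projective varieties of Picard number two}, in: Automorphisms in birational and affine geometry, Springer, 2014.

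\end{thebibliography}
\end{document}
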